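# Heights of isogenous triples and the Zilber–Pink conjecture for $Y(1)^3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the height of a point on a curve in $Y(1)^3$ whose coordinates are $j$-invariants of three isogenous elliptic curves. The bound is polynomial in the degree of the point. We deduce the Zilber–Pink conjecture for $Y(1)^3$, with no assumption of asymmetry or degeneration.

## 1. Introduction

Identify $Y(1)$ with the $j$-line. Write $a\sim b$ if the elliptic curves with invariants $a,b$ are isogenous, that is, if $\Phi_N(a,b)=0$ for some modular polynomial $\Phi_N$. An irreducible curve $C\subset Y(1)^n$ is *Hodge generic* if no coordinate is a constant CM value and no $\Phi_N(x_i,x_j)$ with $i\ne j$ vanishes identically on $C$.

A point $x$ is *unlikely* if it lies on a special subvariety of codimension at least 2. Explicitly, one of the following holds for some distinct indices:

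- **(a)** $x_i$ and $x_j$ are CM;
- **(b)** $x_i$ is CM and $x_j\sim x_k$;
- **(c)** $x_i\sim x_j\sim x_k$, and these are not CM;
- **(d)** $x_i\sim x_j$ and $x_k\sim x_l$.

The Zilber–Pink conjecture predicts that a Hodge generic curve has only finitely many unlikely points. The obstacle is to control the heights of isogenous $j$-invariants.

### Previous results

Making a classical estimate explicit, Pazuki [Paz] proved that an isogeny of degree $N$ forces
$$|h(j_1)-h(j_2)|\le 9.204+12\log N. \tag{1}$$
On a curve, this bounds the height of a point with $x_i\sim x_j$, provided the functions $x_i,x_j$ have different degrees. The best results on the conjecture that I know are the following (the literature is cited from memory).

- Habegger and Pila [HP1] used an inequality of type (1) to treat *asymmetric* curves over $\overline{\mathbb Q}$. For $n=3$, these are the curves whose three coordinate degrees are not all equal.
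- Pila [Pi2] treated curves in $Y(1)^3$ not defined over $\overline{\mathbb Q}$.
- Daw and Orr [DO] treated curves whose closure contains $(\infty,\dots,\infty)$. Papas [Pap] obtained extensions to boundary points whose finite coordinates are CM.
- Daw, Orr and Papas [DOP] treated curves in $Y(1)^3$ that meet a modular curve in the boundary. They also treated points that are close to a fixed base point at few supersingular places.

### New results

**Theorem A.** *Every Hodge generic curve in $Y(1)^3_{\mathbb C}$ has only finitely many unlikely points.*

Together with the André–Oort theorem [Pi1], this is the full Zilber–Pink conjecture for $Y(1)^3$. For example, only finitely many $t\in\mathbb C$ satisfy $\frac1{t-1}\sim\frac1{t-2}\sim\frac1{t-4}$. The results above do not cover this curve.

The main step is a height bound. For a point $x\in Y(1)^3$ of type (c), let $N(x)$ be the largest of the three minimal isogeny degrees.

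**Theorem B.** *Let $C\subset Y(1)^3$ be a Hodge generic curve over $\overline{\mathbb Q}$ with no constant coordinate. There is a constant $c$ such that every $x\in C$ of type (c) satisfies*
$$\max\{h(x),N(x)\}\le c\,[\mathbb Q(x):\mathbb Q]^c .$$

In higher dimension, this leaves a single configuration open.

**Theorem C.** *Let $C\subset Y(1)^n$ be a Hodge generic curve over $\overline{\mathbb Q}$ with no constant coordinate. All but finitely many unlikely points of $C$ satisfy (d) for four indices with $\deg x_i=\deg x_j$ and $\deg x_k=\deg x_l$ on $C$.*

I do not settle that configuration, which requires $n\ge4$. The constant in Theorem B is ineffective, because it depends on the choice of one point of type (c).

### Method

Fix one point $s$ of type (c). A fixed proportion of the height of another such point $x$ comes from places $v$ where $x$ is close to $s$. At these places, the $\ell$-torsion at $s$ can be transported to the $\ell$-torsion at $x$. Proposition 4 shows, roughly, that if the transport maps satisfy a common relation at places carrying a noticeable share of the height, then the height is small.

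To find relations, we compare $x$ with its conjugate under a Frobenius element at $v$. Either this gives a nontrivial identity of traces, or it forces two endomorphisms of the reduction to commute. This works at supersingular places too. Since $x$ has only $[\mathbb Q(x):\mathbb Q]$ conjugates, few relations are needed.

Seeking relations at places close to a base point is the idea of the Bombieri–André $G$-function method [A], as used in [DO, Pap, DOP]. Here finite covers replace $G$-functions, in the tradition of Runge's method and Weil's decomposition theorem [B]. The new ingredients are Proposition 4 and the Frobenius comparison. The passage from heights to finiteness is the Pila–Zannier strategy, as carried out in [HP1].

## 2. Conventions and quoted results

Places $v$ are places of $\overline{\mathbb Q}$, normalized to extend the usual absolute values of $\mathbb Q$. The completion is $\mathbb C_v$. Each set of places or function of $v$ below depends only on the restriction of $v$ to some number field $F$, and we write
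$$\int_S f=\sum_{w\in S|_F}\frac{[F_w:\mathbb Q_w]}{[F:\mathbb Q]}f(w).$$
For a tuple $x$, put $|x|_v=\max_i|x_i|_v$ and $h(x)=\int\log^+|x|_v$. The height of a polynomial is that of its tuple of coefficients. For $x\neq s$, put
$$\delta_v(x,s)=\log^+\frac1{|x-s|_v}.$$
The letter $c$ denotes positive constants that depend only on the fixed data and may change at each occurrence.

Besides (1), standard facts on elliptic curves and heights, and Siegel's class number bound, we use the following.

**(Q1) Modular polynomials** [Paz, Cor. 4.3]. The degree and height of $\Phi_N$ are at most $(2N)^c$.

**(Q2) Isogeny estimates** [MW, GR]. If $j_1\sim j_2$ lie in a number field of degree $d$, there is an isogeny between the curves of degree at most $c\,(d(1+h(j_1)))^c$, with $c$ absolute.

**(Q3) Heights of varieties.** For an irreducible $W\subset\mathbb A^m_{\overline{\mathbb Q}}$, let $h(W)\ge0$ be the Fubini–Study height of its projective closure. Define the *size* of $W$ as $\max(2,\deg W,h(W))$.

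- *Arithmetic Bézout* [BGS]. If $W$ has size at most $B$, and a polynomial $G$ of degree and height at most $B$ does not vanish identically on $W$, then each component of $W\cap\{G=0\}$ has size at most $B^{c(m)}$.
- *Zhang's inequality* [Z, Thm. 5.2]. If $W$ has size at most $B$, its points of height at most $B+1$ are Zariski dense.

**(Q4) The Milnor–Thom bound.** A subset of a fixed $\mathbb R^n$ defined by a bounded number of polynomial equations and inequalities of degree at most $B\ge2$ has at most $B^c$ connected components.

**(Q5) The theorem of the fixed part** [De, §4.1]. For two elliptic schemes over a smooth connected complex variety, the monodromy-equivariant maps between their rational first homology groups form a sub-Hodge structure at every point.

**(Q6) Pila–Wilkie counting**, in the form [HP2, Cor. 7.2]. Let $\mathcal Z\subset\mathbb R^a\times\mathbb R^b$ be definable in $\mathbb R_{\rm an,exp}$, and let $\epsilon>0$. There is $c$ with the following property. Suppose the points $(g,z)\in\mathcal Z$ with $g\in\mathbb Z^a$ and $|g|\le T$, where $T\geq 1$, have more than $cT^\epsilon$ distinct coordinates $z$. Then $\mathcal Z$ contains a continuous path $(g(t),z(t))$ with $g$ semialgebraic and $z$ nonconstant.

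## 3. Torsion in the Legendre family

Let $U=\mathbb A^1\setminus\{0,1\}$. For $\lambda\in U$, let $E_\lambda$ be the curve $Y^2=X(X-1)(X-\lambda)$, and let $J(\lambda)$ be its $j$-invariant. The map $J:U\to Y(1)$ is finite of degree 6. Throughout, $\ell$ is an odd prime.

The division polynomial $\Psi_\ell\in\mathbb Z[\lambda][X]$ has leading coefficient $\ell$. By the usual recurrences, its degree and height are at most $\ell^c$. Hence, for $\lambda\in U(\mathbb C_v)$, every nonzero point $(X,Y)\in E_\lambda[\ell]$ satisfies
$$|(X,Y)|_v\le A_v\max(1,|\lambda|_v)^{\ell^c},\qquad\text{where } A_v\ge1,\quad\int\log A_v\le\ell^c. \tag{2}$$

### 3.1. Transport

Fix $a\in U(\overline{\mathbb Q})$. By Hensel's lemma, each nonzero $Q\in E_a[\ell]$ lifts uniquely to an $\ell$-torsion point $Q(t)=(X_Q(t),Y_Q(t))$ of $E_{a+t}$ over $\overline{\mathbb Q}[[t]]$.

For a power series $f=\sum f_\nu t^\nu$ in one or several variables, let $\|f\|_{v,\rho}$ be $\sum|f_\nu|_v\rho^{|\nu|}$ if $v$ is infinite, and $\sup|f_\nu|_v\rho^{|\nu|}$ if $v$ is finite. These norms are submultiplicative.

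**Lemma 1.** *There are $R_v\ge1$ with $\int\log R_v\le\ell^{c(a)}$ such that $\|f\|_{v,1/R_v}\le R_v$ for each of the series $f=a+t,\ X_Q,\ Y_Q$.*

*Proof.* The equations $\Psi_\ell=0$ and $Y^2=X(X-1)(X-\lambda)$ have invertible Jacobian in $(X,Y)$ at $(Q,a)$. So $u=Q(t)-Q$ solves a system $u=G(t,u)$ with $G(0,0)=0$ and $\partial_uG(0,0)=0$. Here $G$ is a pair of polynomials of degree and height at most $\ell^c$.

Let $K_v$ be the maximum of $1$, $|a|_v$, and, over all $Q$, of $|Q|_v$ and the absolute values of the coefficients of $G$. Then $\int\log K_v\le\ell^c$.

A monomial of $G$ of degree $i$ in $t$ and $j$ in $u$ has $2i+j\ge2$. By induction, the coefficient of $t^k$ in $u$ is therefore at most $K_v^{2k-1}$ at finite places. At infinite places it is at most $\gamma_kK_v^{2k-1}$, where $\gamma=\sum_{k\ge1}\gamma_kt^k$ solves the majorant equation
$$\gamma=(1-t)^{-1}(1-\gamma)^{-2}-1-2\gamma.$$
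This series converges near $0$ by the implicit function theorem. Take $R_v=K_v^2$ at finite places, and a large absolute constant times $K_v^2$ at infinite places. ∎

Let $b\in U(\overline{\mathbb Q})$. If all the series $Q(t)$ converge absolutely at $t=b-a$ in $\mathbb C_v$, evaluation defines the *transport map*
$$\iota_v^{a,b}:E_a[\ell]\to E_b[\ell],\qquad Q\mapsto Q(b-a),\quad 0\mapsto0.$$
In particular, it is defined when $|b-a|_v<1/R_v$.

**Lemma 2.**

1. *The map $\iota_v^{a,b}$ is a group isomorphism preserving the Weil pairing.*
2. *For $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$, we have $\iota_{\sigma v}^{\sigma a,\sigma b}=\sigma\,\iota_v^{a,b}\,\sigma^{-1}$.*
3. *Suppose $v$ is finite, $v\nmid2\ell$, $|a|_v=|a-1|_v=1$ and $|b-a|_v<1$. Then $E_a$ and $E_b$ have the same good reduction $\bar E$. The map $\iota_v^{a,b}$ is defined and induces the identity of $\bar E[\ell]$.*

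*Proof.* For the first part, take the ring of series over $\overline{\mathbb Q}$ that converge absolutely at $b-a$, and invert $(a+t)(a+t-1)$. Over this domain, the finite étale group scheme $E_{a+t}[\ell]$ has $\ell^2$ sections. So it is constant, with constant Weil pairing. Now specialize at $t=0$ and $t=b-a$.

For the second part, apply $\sigma$ to the partial sums. For the third, $E_{a+t}[\ell]$ is finite étale over the ring of power series with $v$-integral coefficients. So $Q(t)$ has $v$-integral coefficients by Hensel's lemma. ∎

### 3.2. Monodromy

Call an irreducible $W\subset\mathbb A^m$ meeting $U^m$ *free* if no coordinate $\lambda_i$ is constant on $W$, and no $\Phi_N(J(\lambda_i),J(\lambda_j))$ with $i\ne j$ vanishes identically on $W\cap U^m$.

**Lemma 3.** *Let $W$ be free of degree at most $B\ge2$. Over a smooth dense open subset of $W$, the monodromy group of $(E_{\lambda_1},\dots,E_{\lambda_m})$ has Zariski dense image in $\mathrm{PGL}_2^m$. It surjects onto $\mathrm{SL}_2(\mathbb F_\ell)^m$ for all but at most $B^{c(m)}$ primes $\ell$.*

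*Proof.* Generic linear projections show that $W$ is cut out by polynomials of degree at most $B$ whose Jacobian has rank $\operatorname{codim}W$ at a general point. Let $W^\circ\subset W(\mathbb C)\cap U^m$ be the locus where this rank is attained. It is a connected manifold. Taking sums of squared absolute values, we can define it by one real equation and one inequality of degree at most $cB$. Let $\rho_i:\pi_1(W^\circ)\to\mathrm{SL}_2(\mathbb Z)$ be the monodromy of $E_{\lambda_i}$.

*One factor.* On a general linear curve section of $W$, the function $\lambda_i$ is nonconstant of degree at most $B$. So the image of $\pi_1(W^\circ)$ in $\pi_1(U)$ has index at most $B$, and the image of $\rho_i$ has index at most $cB$. This image is Zariski dense. It contains upper and lower elementary matrices with off-diagonal entries in $[1,cB]$. Hence $\rho_i$ is surjective modulo every $\ell>cB$.

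A subgroup of a finite product of perfect groups that surjects onto each pair of factors is the whole product (Ribet's lemma, proved by taking iterated commutators). It remains to treat pairs $i\neq j$.

*Density for a pair.* Suppose the image is not dense in $\mathrm{PGL}_2^2$. By Goursat's lemma, its closure is the graph of conjugation by an element of $\mathrm{PGL}_2(\mathbb Q)$. On a cover of degree at most 2, the two rational local systems are then isomorphic and absolutely irreducible. The equivariant maps between them form a line, which has Hodge type $(0,0)$ by (Q5). So $E_{\lambda_i}$ and $E_{\lambda_j}$ are isogenous at every complex point of $W^\circ$. As there are only countably many $\Phi_N$, one of them vanishes identically, contradicting freeness.

*Small generators.* Cover $U(\mathbb C)$ by the five convex sets
$$\operatorname{Im}\lambda>0,\quad \operatorname{Im}\lambda<0,\quad \operatorname{Re}\lambda<0,\quad 0<\operatorname{Re}\lambda<1,\quad \operatorname{Re}\lambda>1 .$$
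Trivialize the homology of $E_\lambda$ on each. This gives a fixed finite set of transition matrices.

Cover $W^\circ$ by the connected components of the sets $\lambda_i^{-1}(O)\cap\lambda_j^{-1}(O')$, with $O,O'$ among these five. By (Q4) there are at most $B^c$ components. The image of $(\rho_i,\rho_j)$ consists of the products of transition matrices along based closed paths in the intersection graph of this cover. A spanning tree gives generators that are products of at most $B^c$ transition matrices. Their entries are at most $\exp(B^c)$.

*Reduction modulo $\ell$.* Consider the linear span of the image of $(\operatorname{Ad}\rho_i,\operatorname{Ad}\rho_j)$ in $M_3(\mathbb Q)^2$. It has dimension at most 18, so it is spanned by words of length at most 18 in the generators and their inverses. By density, the difference of the two traces is not zero on this span. Since $\operatorname{tr}\operatorname{Ad}g=(\operatorname{tr}g)^2-1$, some $\gamma$ satisfies
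$$0<\left|(\operatorname{tr}\rho_i(\gamma))^2-(\operatorname{tr}\rho_j(\gamma))^2\right|\le\exp(B^c). \tag{3}$$

Let $\ell>\max(3,cB)$, and suppose the image in $\mathrm{SL}_2(\mathbb F_\ell)^2$ is proper. By Goursat's lemma, its projective image is the graph of an automorphism of $\mathrm{PSL}_2(\mathbb F_\ell)$. Every such automorphism is conjugation by an element of $\mathrm{PGL}_2(\mathbb F_\ell)$. So $\ell$ divides the integer in (3), which has at most $B^c$ prime factors. ∎

## 4. A theorem of Runge type

For $s,x\in U^m(\overline{\mathbb Q})$, write $\iota_v=(\iota_v^{s_i,x_i})_{i\le m}$. By Lemma 2(1), this tuple has about $\ell^{3m}$ possible values.

**Proposition 4.** *Fix $s\in U^m(\overline{\mathbb Q})$. There is $c=c(s)$ with the following property. Let $\Delta\ge2$, let $x\in U^m(\overline{\mathbb Q})$ be different from $s$, and let $S$ be a set of places. Assume:*

- **(H1)** $\int_S\delta_v(x,s)\ge h(x)/\Delta$.
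- **(H2)** *For all but at most $\Delta$ odd primes $\ell$, the tuple $\iota_v$ takes at most $\Delta\,\ell^{3m-1}$ values, as $v$ runs over the places of $S$ not above $\ell$ at which it is defined.*

*Then either $h(x_i)\le\Delta^c$ for some $i$, or there is an isogeny $E_{x_i}\to E_{x_j}$ of degree at most $\Delta^c$ for some $i\ne j$.*

*Proof.* We use a descent on dimension.

**Claim.** *Let $B\ge\Delta$, and suppose $x$ lies on a free variety $W$ of size at most $B$. Then either $h(x)\le B^c$, or $x$ lies on an irreducible $W'\subsetneq W$ of size at most $B^c$.*

Assume the claim, and start from $W=\mathbb A^m$. A point is not free. So after at most $m$ steps, either $h(x)\le\Delta^c$, or $x$ lies on a non-free $W$ of size at most $\Delta^c$.

If some $\lambda_i$ is constant on this $W$, Zhang's inequality gives $h(x_i)\le\Delta^c$. Otherwise some pair $(J(\lambda_i),J(\lambda_j))$ maps $W$ dominantly to a curve $\Phi_N=0$. A general fibre of $J(\lambda_i)$ on $W$ has at most $6\deg W$ components. The function $J(\lambda_j)$ is constant on each of them and takes at least $N$ values on the fibre. Hence $N\le6\deg W\le\Delta^c$, as required.

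We now prove the claim.

**Step 1: the level.** Put $k=\lceil6\Delta\rceil$. Choose a prime $\ell>2\Delta k^m$ that is not exceptional in (H2) or Lemma 3, and such that the places above $\ell$ contribute at most half of $\int_S\delta_v$. The last condition excludes at most one prime, so we can take $\ell\le B^c$.

Let $Z$ be the set of values in (H2), and put $r=|\mathrm{SL}_2(\mathbb F_\ell)|^m$. Since $r\ge\ell^{3m}/2$,
$$k^m|Z|<r. \tag{4}$$

Fix a primitive $\ell$-th root of unity $\zeta$. Let $\mathcal T\to U^m$ be the finite étale cover of degree $r$ that classifies bases of Weil pairing $\zeta$ in each $E_{\lambda_i}[\ell]$. Let $y$ denote the $4m$ affine coordinates of the basis points.

The preimage $\widetilde W$ of $W\cap U^m$ is reduced, and each of its components dominates $W$. By Lemma 3 it is irreducible. Its function field therefore has a basis $u_1,\dots,u_r$ over $\overline{\mathbb Q}(W)$ consisting of monomials in $y$ of degree at most $D_0=4m\ell^2$.

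Fix a point $\tilde x\in\widetilde W$ above $x$. By (2), there is a positive integer $D\le\ell^c$ with
$$D_0\,h(y(\tilde x))\le D\,(h(x)+1). \tag{5}$$
Put $T=kD$.

**Step 2: the Hilbert function.** Let $H(n)$ be the dimension of the space of polynomials of degree at most $n$ restricted to $W$. Then
$$H(T)\le k^mH(D). \tag{6}$$
Indeed, $H(n)$ counts the standard monomials of degree at most $n$ for a graded monomial order, and divisors of standard monomials are standard. The map $\alpha\mapsto\lfloor\alpha/k\rfloor$ on exponent vectors sends those of degree at most $kD$ to those of degree at most $D$. Its fibres have at most $k^m$ elements.

**Step 3: the auxiliary function.** Let $b_1,\dots,b_{H(D)}$ be monomials in $\lambda$ of degree at most $D$ that are linearly independent on $W$. We seek
$$F=\sum_{\alpha,\beta}f_{\alpha\beta}\,b_\alpha(\lambda)\,u_\beta(y),\qquad f_{\alpha\beta}\in\overline{\mathbb Q}.$$
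If the coefficients are not all zero, then $F$ is a nonzero function on $\widetilde W$.

For $z\in Z$, the isomorphisms $z^{-1}$ carry the bases defining $\tilde x$ to bases of the groups $E_{s_i}[\ell]$. Lift these as in §3.1 to obtain series $y_z(t)$, where $t=(t_1,\dots,t_m)$. Put $F_z(t)=F(s+t,y_z(t))$, and let $F_z^{\le T}$ be its part of total degree at most $T$. We require:
$$F_z^{\le T}(\lambda-s)\ \text{ vanishes on } W\text{ for every }z\in Z. \tag{7}$$

By Zhang's inequality, we can choose $H(T)$ points $p\in W$ of height at most $B+1$ such that a polynomial of degree at most $T$ vanishing at them vanishes on $W$. Thus (7) amounts to $|Z|H(T)$ linear equations in $rH(D)$ unknowns. By (4) and (6), there is a nonzero solution.

Let $R_v$ be the maximum of the numbers given by Lemma 1 for $s_1,\dots,s_m$. A coefficient of an equation attached to $p$ has absolute value at most
$$R_v^{D+D_0}\max(1,R_v|p-s|_v)^T.$$
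So the system has at most $B^c$ coefficients, each of height at most $B^c$. By Cramer's rule, we may take $F$ of height at most $B^c$, with one coefficient equal to 1.

Write $|F|_v$ for the sum ($v$ infinite) or maximum ($v$ finite) of the $|f_{\alpha\beta}|_v$. Then $|F|_v\ge1$ and $\int\log|F|_v\le B^c$.

**Step 4: the case $F(\tilde x)\ne0$.** Let $S'$ consist of the $v\in S$ with $v\nmid\ell$ and $\delta_v>\log R_v$. By (H1) and the choice of $\ell$,
$$\int_{S'}\delta_v\ge\frac{h(x)}{2\Delta}-B^c.$$
For $v\in S'$, the transport $\iota_v$ is defined and equals some $z\in Z$. Then $F(\tilde x)=F_z(x-s)$ in $\mathbb C_v$. Since $x\in W$, the terms of degree at most $T$ sum to zero by (7). Therefore
$$\log|F(\tilde x)|_v\le\log|F|_v+(D+D_0+T)\log R_v-T\delta_v .$$
At all other places we use the trivial bound
$$\log|F(\tilde x)|_v\le\log|F|_v+D\log^+|x|_v+D_0\log^+|y(\tilde x)|_v .$$
The product formula and (5) give
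$$0\le B^c+2D\,h(x)-\frac{T}{2\Delta}h(x)\le B^c-D\,h(x).$$
Hence $h(x)\le B^c$.

**Step 5: the case $F(\tilde x)=0$.** Let $G$ be the norm of $F$ from $\mathcal T$ to $U^m$, so that $G(p)=\prod_{\tilde p\mapsto p}F(\tilde p)$. Then $G(x)=0$. Also $G$ is not identically zero on $W$, because $F$ is nonzero on the irreducible variety $\widetilde W$.

By (2), for every $v$ and every $p\in U^m(\mathbb C_v)$,
$$|G(p)|_v\le\big(|F|_vA_v^{D_0}\big)^r\max(1,|p|_v)^{B^c}.$$
At an infinite place, this shows that the rational function $G$ is a polynomial of degree at most $B^c$. Cauchy's inequalities on the unit polydisc, at every place, then give $h(G)\le B^c$. Let $W'$ be a component of $W\cap\{G=0\}$ through $x$. Arithmetic Bézout bounds its size by $B^c$. ∎

We will verify (H2) by the next lemma. For $g\in\mathrm{GL}_2$, put $\kappa(g)=(\operatorname{tr}g)^2/\det g$. This function is nonconstant, and is invariant under conjugation and scaling.

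**Lemma 5.** *Let $3\le m\le6$. Consider tuples $(g_1,\dots,g_m)\in\mathrm{GL}_2(\mathbb F_\ell)^m$ with prescribed determinants. There is an absolute constant $c_0$ such that each of the following relations has at most $c_0\ell^{3m-1}$ solutions:*

- **(R1)** $\kappa(g_1^{-1}g_2)=t$, *for a given $t\in\mathbb F_\ell$;*
- **(R2)** $\kappa(g_a^{-1}g_b)=\kappa(g_e^{-1}g_f)$, *for given distinct two-element sets $\{a,b\}$ and $\{e,f\}$;*
- **(R3)** $(g_1^{-1}g_2)^2$ *commutes with* $(g_1^{-1}g_3)^2$.

*Proof.* Each relation fails somewhere on $\mathrm{GL}_2(\overline{\mathbb F}_\ell)^m$. This is clear for (R1). In (R2), one side depends on a matrix absent from the other. For (R3), take $g_1=1$ and let $g_2,g_3$ be upper and lower elementary matrices.

The relations are unchanged by scaling the $g_i$. So each also fails somewhere on the geometrically irreducible $3m$-dimensional variety of tuples with the prescribed determinants. The solutions therefore lie in an affine algebraic set of bounded degree and of dimension at most $3m-1$. Such a set has $O(\ell^{3m-1})$ points over $\mathbb F_\ell$. ∎

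## 5. Proof of Theorem B

The preimage of $C$ in $U^3$ is a finite union of curves $\Gamma$ with free closures. Lifting a point changes its degree, and one plus its height, by bounded factors. So we may work on one such $\Gamma$.

Call $x\in\Gamma(\overline{\mathbb Q})$ an *isogenous triple* if the curves $E_{x_i}$ are pairwise isogenous and not CM. If there is none, there is nothing to prove. Otherwise **fix an isogenous triple $s\in\Gamma$**. Constants now depend on $\Gamma$ and $s$.

Let $x\ne s$ be another isogenous triple, and put
$$L=\mathbb Q(s,x),\qquad\Delta=\Delta_0\big([L:\mathbb Q]+\log N(x)\big),$$
where $\Delta_0$ is a sufficiently large constant. We will prove
$$h(x)\le\Delta^c. \tag{8}$$
This suffices. With $d=[\mathbb Q(x):\mathbb Q]$, (8) and (Q2) give $N(x)\le c(d+\log N(x))^c$. Hence $N(x)\le cd^c$, and then $h(x)\le cd^c$.

### 5.1. Preliminaries

For a set $S$ of places, call $\mu(S)=\int_S\delta_v(x,s)$ its *mass*. We need three facts.

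**(F1)** $h(x)\le c(1+h(x_i))$ for each $i$. This holds because the coordinates are nonconstant on $\Gamma$.

**(F2)** If there is an isogeny $E_{x_i}\to E_{x_j}$ of degree at most $M$, with $i\ne j$, then $h(x)\le(2M)^c$. Indeed, $x$ lies in the proper intersection of $\Gamma$ with some $\Phi_{M'}(J(\lambda_i),J(\lambda_j))=0$, where $M'\le M$. Clear denominators and apply (Q1) and (Q3).

**(F3)** The total mass is at least $2\varepsilon h(x)-c$, for a constant $\varepsilon>0$. To see this, choose a point $\tilde s$ above $s$ on the smooth projective model of $\Gamma$. All the functions $\lambda_i-s_i$ vanish at $\tilde s$. So the local Weil height of $x$ for the divisor $(\tilde s)$ is at most $\delta_v(x,s)+c_v$, with $c_v$ independent of $x$ and $\int c_v<\infty$. Sum over $v$, and use that $(\tilde s)$ is ample.

For isogenous non-CM curves, $\operatorname{Hom}(E,E')\cong\mathbb Z$. Its two generators are exactly the cyclic isogenies, and we call them *minimal*. Choose minimal isogenies
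$$\phi_i:E_{x_1}\to E_{x_i},\qquad\psi_i:E_{s_1}\to E_{s_i},$$
with $\phi_1$ and $\psi_1$ the identity maps. We use only odd primes $\ell$ not dividing their degrees. This excludes at most $\Delta/2$ odd primes.

Where transport is defined, put
$$g_i=g_i(v)=\phi_i^{-1}\circ\iota_v^{s_i,x_i}\circ\psi_i:\ E_{s_1}[\ell]\to E_{x_1}[\ell].$$
In fixed bases these are invertible matrices, and they determine the transport maps. By Lemma 2(1), their determinants do not depend on $v$.

### 5.2. No single place has large mass

**Lemma 6.** *If $A\ge\Delta$ and some place $w$ of $L$ has mass at least $h(x)/A$, then $h(x)\le A^c$.*

*Proof.* The group $\mathrm{Gal}(\overline{\mathbb Q}/L)$ acts transitively on the places above $w$, and fixes each $\phi_i,\psi_i$ up to sign. By Lemma 2(2), $g_i(\sigma v)=\pm\sigma g_i(v)\sigma^{-1}$. So $\kappa(g_1^{-1}g_2)$ has the same value at all $v\mid w$ where it is defined.

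This is a relation (R1). By Lemma 5, Proposition 4 applies with parameter $A$. Conclude by (F1) or (F2). ∎

### 5.3. Discarding bad primes

Let $c_1\ge1$ be at least the constant of Proposition 4 for each of the finitely many tuples of length at most 6 whose entries are conjugates of coordinates of $s$. It does not depend on $\Delta_0$. Put
$$M=\Delta^{c_1}.$$
Call $a,b\in U$ *neighbours* if there is an isogeny $E_a\to E_b$ of degree at most $M$. By (F2), we may assume:
$$\text{no two of }E_{x_1},E_{x_2},E_{x_3}\text{ are linked by an isogeny of degree}\le M^2. \tag{9}$$

Let $a,a'$ run over the conjugates of the coordinates of $s$, and let $G$ run over the cyclic subgroups of $E_a$ of order at most $M$. Consider the nonzero numbers among
$$a,\quad a-1,\quad J(a),\quad J(a)-1728,\quad j(E_a/G)-J(a'). \tag{10}$$
The first four are always nonzero, since $a\in U$ and $E_a$ is not CM. Let $\mathcal P$ consist of $\infty$, the primes $p\le M$, and the primes below a place at which one of these nonzero numbers is not a unit.

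There are at most $\Delta^c$ numbers in (10). Each has degree at most $\Delta^c$ and, by (1), height at most $\Delta^c$. A nonzero number of degree $n$ and height $h$ is a non-unit above at most $2nh/\log2$ primes. Hence $|\mathcal P|\le\Delta^{c_2}$ for some constant $c_2$.

Apply Lemma 6 with $A=\Delta^{c_2+2}$. Either (8) holds, or the places above $\mathcal P$ have total mass at most $h(x)/\Delta$. By (F3), we may therefore assume that $h(x)>0$ and that the remaining places have mass at least $\varepsilon h(x)$.

### 5.4. The Frobenius conjugate

A *Frobenius element* at $v\mid p$ is an element of the decomposition group of $v$ in $\mathrm{Gal}(\overline{\mathbb Q}/\mathbb Q)$ that induces the $p$-th power map on the residue field.

For an embedding $\tau:L\to\overline{\mathbb Q}$, let $S_\tau$ be the set of places $v$ not above $\mathcal P$ such that $\delta_v(x,s)>0$ and some Frobenius element $\sigma_v$ at $v$ restricts to $\tau$. Membership depends only on the restriction of $v$ to the Galois closure of $L$. These $[L:\mathbb Q]$ sets cover all remaining places with $\delta_v>0$. So one of them, $S=S_\tau$, satisfies
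$$\mu(S)\ge\frac{\varepsilon h(x)}{[L:\mathbb Q]}\ge\frac{2h(x)}\Delta. \tag{11}$$

Put $x'=\tau x$ and $s'=\tau s$. For $v\in S$, the element $\sigma_v$ is a $v$-adic isometry, so
$$|x_i'-s_i'|_v=|x_i-s_i|_v<1. \tag{12}$$
Thus $E_{x_i}$ and $E_{s_i}$ have a common good reduction $\bar E_i$. Likewise $E_{x_i'}$ and $E_{s_i'}$ have the common reduction $\bar E_i'=\bar E_i^{(p)}$.

Define $\phi_i',\psi_i',g_i'$ for $(s',x')$ as we did for $(s,x)$. By minimality, $\sigma_v(\phi_i)=\pm\phi_i'$ and $\sigma_v(\psi_i)=\pm\psi_i'$. For $v\in S$ with $v\nmid\ell$, Lemma 2 shows that all transports are defined and that $g_i'=\pm\sigma_vg_i\sigma_v^{-1}$. Consequently
$$\kappa(g_i^{-1}g_j)=\kappa(g_i'^{-1}g_j')\qquad\text{for all } i,j. \tag{13}$$

Before using (13), we must remove the coordinates of $x'$ that are neighbours of coordinates of $x$.

### 5.5. Removing neighbours

Let $I$ be the set of $j$ such that $x_j'$ is a neighbour of some $x_i$. By (9) and its conjugate, this $i=\pi(j)$ is unique, and $\pi:I\to\{1,2,3\}$ is injective. For $j\in I$, choose a minimal isogeny $\theta_j:E_{x_{\pi(j)}}\to E_{x_j'}$. Its degree is at most $M$.

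**Lemma 7.** *For each $j\in I$, there is a minimal isogeny $\eta_j:E_{s_{\pi(j)}}\to E_{s_j'}$ such that the reductions satisfy $\bar\theta_j=\pm\bar\eta_j$ at every $v\in S$.*

*Proof.* Put $i=\pi(j)$, and let $v\in S$ lie above $p$. Since $p>M$, the isogeny $\bar\theta_j$ is separable, and its kernel is the reduction of a cyclic subgroup $G\subset E_{s_i}$ of order at most $M$. Hence $j(E_{s_i}/G)\equiv J(s_j')$ modulo $v$. By the definition of $\mathcal P$, these two numbers are equal.

So there is an isogeny $E_{s_i}\to E_{s_j'}$ with kernel $G$. It is cyclic, hence minimal, hence independent of $v$ up to sign. Its reduction differs from $\bar\theta_j$ by an automorphism of $\bar E_j'$. That automorphism is $\pm1$, because $j(\bar E_j')\ne0,1728$. ∎

We now also exclude the primes $\ell$ dividing some $\deg\theta_j=\deg\eta_j$. There are at most $3c_1\log_2\Delta$ of them, which is at most $\Delta/2$ when $\Delta_0$ is large.

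By Lemmas 7 and 2(3), for $j\in I$ and $i=\pi(j)$,
$$g_j'=\pm\big(\phi_j'^{-1}\theta_j\phi_i\big)\,g_i\,\big(\psi_j'^{-1}\eta_j\psi_i\big)^{-1}.$$
The first bracket is an invertible element of the rank one module $\operatorname{Hom}(E_{x_1},E_{x_1'})\otimes\mathbb Z_{(\ell)}$. So it is independent of $j$ up to a scalar unit. The same holds for the second bracket. We can therefore choose the bases of $E_{x_1'}[\ell]$ and $E_{s_1'}[\ell]$, independently of $v$, so that
$$g_j'=g_{\pi(j)}\quad\text{in }\mathrm{PGL}_2(\mathbb F_\ell)\qquad(j\in I,\ v\in S,\ v\nmid\ell). \tag{14}$$

Consider the tuples
$$\hat x=\big(x_1,x_2,x_3,(x_j')_{j\notin I}\big),\qquad\hat s=\big(s_1,s_2,s_3,(s_j')_{j\notin I}\big)$$
of length $m=6-|I|$. By (9), its conjugate, and the definition of $I$, **no two coordinates of $\hat x$ are neighbours**. Also $h(\hat x)\le2h(x)$. So (11) and (12) show that $(\hat x,\hat s,S)$ satisfies (H1).

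For $j\notin I$, let $\pi(j)\in\{4,\dots,m\}$ be the position of $x_j'$ in $\hat x$, and put $g_{\pi(j)}=g_j'$. Now $\pi$ is an injection $\{1,2,3\}\to\{1,\dots,m\}$, and (14) holds for all $j$. The matrices $g_1,\dots,g_m$ determine the transport from $\hat s$ to $\hat x$, and their determinants are independent of $v$.

### 5.6. The relation

We show that one relation from Lemma 5 holds at all $v\in S$ with $v\nmid\ell$.

**Case 1: $\pi(i)\ne i$ for some $i$.** Some pair $\{i,j\}\subset\{1,2,3\}$ then differs from $\{\pi(i),\pi(j)\}$, since a map preserving all three pairs fixes each index. By (13) and (14),
$$\kappa(g_i^{-1}g_j)=\kappa\big(g_{\pi(i)}^{-1}g_{\pi(j)}\big).$$
This is a relation (R2).

**Case 2: $\pi(i)=i$ for all $i$.** Then $I=\{1,2,3\}$ and $m=3$. Fix $v\in S$ above $p\neq\ell$, and put
$$\alpha_i=\bar\phi_i^{-1}\bar\psi_i\in\mathcal D:=\operatorname{End}(\bar E_1)\otimes\mathbb Q,\qquad\alpha_i'=\bar\phi_i'^{-1}\bar\psi_i'.$$
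The element $\alpha_i$ is $\ell$-integral. By Lemma 2(3), it acts on $\bar E_1[\ell]=E_{s_1}[\ell]$ as $g_1^{-1}g_i$.

We compute $\alpha_i'$ in two ways. Let $\mathrm{Fr}:\bar E_1\to\bar E_1'$ be the Frobenius isogeny, of degree $p$. Since $\bar\phi_i'=\pm\bar\phi_i^{(p)}$ and $\bar\psi_i'=\pm\bar\psi_i^{(p)}$,
$$\alpha_i'=\pm\,\mathrm{Fr}\,\alpha_i\,\mathrm{Fr}^{-1}.$$
On the other hand, the Hom groups in characteristic zero have rank one, so
$$\phi_i'\in\mathbb Q^\times\theta_i\phi_i\theta_1^{-1},\qquad\psi_i'\in\mathbb Q^\times\eta_i\psi_i\eta_1^{-1}.$$
Reducing and applying Lemma 7, we get
$$\alpha_i'\in\mathbb Q^\times\,\bar\theta_1\alpha_i\bar\theta_1^{-1}.$$

Put $\beta=\bar\theta_1^{-1}\mathrm{Fr}\in\mathcal D$. The two computations give $\beta\alpha_i\beta^{-1}=q_i\alpha_i$ with $q_i\in\mathbb Q^\times$. Comparing degrees gives $q_i=\pm1$. Thus $\beta$ commutes with $\alpha_2^2$ and $\alpha_3^2$.

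The degree $p/\deg\theta_1$ of $\beta$ is not a rational square, because $p>M\geq\deg\theta_1$. So $\beta\notin\mathbb Q$. The algebra $\mathcal D$ is a quadratic field or a quaternion division algebra. In either case, the centralizer of $\beta$ is the field $\mathbb Q(\beta)$. Hence $\alpha_2^2$ and $\alpha_3^2$ commute, which gives (R3).

**Conclusion.** In both cases Lemma 5 gives (H2), since $\Delta\ge c_0$ and we have excluded at most $\Delta$ odd primes. Apply Proposition 4 to $(\hat x,\hat s,S)$. No two coordinates of $\hat x$ are neighbours, so some coordinate has height at most $\Delta^{c_1}$. That coordinate is a conjugate of some $x_i$. Now (F1) gives (8), and Theorem B is proved. ∎

## 6. Proofs of Theorems C and A

This section follows the method of [HP1].

*Proof of Theorem C.* Fix one of the types (a)–(d), together with its indices. In type (d), assume that one of the two pairs has unequal degrees, say $\deg x_i\ne\deg x_j$. We show that the set $\Sigma$ of points of $C$ of this type is finite.

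The type imposes two conditions. For $x\in\Sigma$, let $\mathcal N(x)$ be the maximum of the absolute CM discriminants and minimal isogeny degrees in these two conditions. Since $C$ is Hodge generic, the points of $\Sigma$ are algebraic, and only finitely many have $\mathcal N(x)$ below a given bound.

**Large Galois orbits.** With $d=[\mathbb Q(x):\mathbb Q]$, we claim that
$$\mathcal N(x)\le cd^c. \tag{15}$$

In type (c), this is Theorem B applied to the projection of $C$ to the three coordinates.

In types (a) and (b), Siegel's bound gives $|D|\le cd^3$ for the discriminant $D$ of a CM coordinate $x_i$. This coordinate is an algebraic integer whose conjugates are at most $e^{\pi\sqrt{|D|}}+c$ in absolute value. So $h(x)\le c(1+h(x_i))\le cd^{3/2}$, and (Q2) gives (15).

In type (d), the ratio $h(x_i)/h(x_j)$ tends to $\deg x_i/\deg x_j\neq1$ as $h(x)\to\infty$ on $C$. So (1) gives $h(x)\le c(1+\log\mathcal N(x))$, and (Q2) again gives (15).

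**Counting.** Let $\mathcal F$ be the standard fundamental domain in the upper half plane $\mathbb H$. Write $x=j(z)$ with $z\in\mathcal F^n$. Each of the two conditions gives an equation $z_b=gz_a$, where $g$ is an integer matrix with positive determinant and entries at most $c\mathcal N(x)^c$ in absolute value. For an isogeny, this is [HP1, Lemma 5.2]. For a CM condition, we have $a=b$, and the reduced quadratic equation of $z_a$ supplies a nonscalar $g$.

Let $\mathcal Z$ be the set of $(g,g',z)\in\mathrm{GL}_2^+(\mathbb R)^2\times\mathcal F^n$ satisfying $j(z)\in C$ and the two equations, with the matrix required to be nonscalar in a CM condition. It is definable in $\mathbb R_{\rm an,exp}$, because $j|_{\mathcal F}$ is (Peterzil–Starchenko).

Suppose $\Sigma$ is infinite. Then $d$ is unbounded, by (15). The conjugates of $x$ over a field of definition of $C$ give at least $d/c$ distinct points $z$, with integer matrices of size at most $cd^c$. For large $d$, (Q6) gives a path $(g(t),g'(t),z(t))$ in $\mathcal Z$ with $(g,g')$ semialgebraic and $z$ nonconstant.

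The pairs $(g(t),g'(t))$ lie in a complex algebraic set of dimension at most 1. For each pair of invertible matrices, nonscalar where required, the two equations define a set of dimension $n-2$ in $(\mathbb P^1)^n$. So the path $z(t)$ lies in an algebraic hypersurface $V$. Its image is an uncountable subset of the analytic curve $j^{-1}(C)$. Hence $V$ contains a local branch of $j^{-1}(C)$.

Lift a general point of this branch to a component $\Gamma$ of the preimage of $C$ in $U^n$. There the $z_i$ are period ratios of the curves $E_{\lambda_i}$. By analytic continuation, $V$ contains the orbit of a point of $\mathbb H^n$ under the monodromy group of $\Gamma$. The closure of $\Gamma$ is free, so this orbit is Zariski dense by Lemma 3. This contradiction shows that $\Sigma$ is finite. ∎

*Proof of Theorem A.* If $C$ is not defined over $\overline{\mathbb Q}$, the statement is Pila's theorem [Pi2]. If $C$ is defined over $\overline{\mathbb Q}$ and has a constant coordinate, it is asymmetric, and [HP1, Thm. 1] applies. In all remaining cases Theorem C applies, and type (d) cannot occur because $n=3$. ∎
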